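# Bound States in Periodic Waveguides with Smooth Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a real, scalar, second order elliptic operator with smooth periodic coefficients on a cylinder can have an eigenvalue. This disproves the waveguide form of the absolute continuity conjecture for periodic operators. The example is three-dimensional, which is the lowest possible, and its coefficients can be taken arbitrarily $C^\infty$-close to those of the Laplacian. In higher dimensions we also obtain real-analytic examples, and straight Euclidean waveguides with Dirichlet or Neumann walls. The conjecture for a lattice of full rank in $\mathbb R^d$ remains open.

## 1 Introduction

Waves in an anisotropic medium that fills a straight waveguide $\mathbb R^m\times U$ of dimension $d$ are governed by the operator

$$H=-\nabla\cdot A\nabla. \tag{1.1}$$

The cross-section $U$ is either a flat torus or a bounded Euclidean domain with smooth boundary. In the second case we impose the Dirichlet or the Neumann (conormal) condition. The matrix $A$ is real, symmetric and positive definite. It is smooth up to the boundary, and periodic with respect to a lattice in $\mathbb R^m$.

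By Floquet theory the spectrum of $H$ is absolutely continuous unless some band is constant, in which case $H$ has an eigenvalue of infinite multiplicity [9]. Physically, this would be a wave that stays trapped in a medium with no defect. The absolute continuity conjecture says that this never happens for second order operators with sufficiently regular coefficients. It has been studied both in $\mathbb R^d$ and in waveguides; see [7], [9], [10], [11].

When the leading part is the Laplacian, the conjecture was proved in $\mathbb R^d$ by Thomas [20] for electric potentials and by Sobolev [17] for magnetic ones. In dimension two, isothermal coordinates give the result for variable $A$, in the plane [14] and in waveguides [16], [18]. In higher dimensions Friedlander [6], [7] treated variable $A$ under a mirror symmetry, and it has been an open problem to remove that assumption.

Two counterexamples show the limits of the conjecture. Filonov's [5] has coefficients that are Hölder continuous but not Lipschitz, and it relies on the failure of unique continuation. That of Kobayashi, Ono and Sunada [8] lives on an abelian covering of a topologically non-trivial circle bundle. We show that neither roughness nor a twisted topology is needed.

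Denote the points of $\mathbb R^3$ by $(x,y,t)$, and put $\mathbb T_Q=\mathbb R/2\pi Q\mathbb Z$ and $\mathbb T=\mathbb T_1$. If $A$ is $2\pi\mathbb Z^3$-periodic, the Fermi variety at energy $\lambda$ is the closed set of those $k\in\mathbb C^3$ for which $Hu=\lambda u$ has a solution $u\not\equiv0$ with $u(\cdot+\gamma)=e^{ik\cdot\gamma}u$ for all $\gamma\in2\pi\mathbb Z^3$.

**THEOREM 1.1.** *Let $r\in\mathbb N$ and $\varepsilon>0$. There are an integer $Q\geq3$, a number $\lambda>0$ and a real, symmetric, positive definite $A\in C^\infty(\mathbb R^3)$, $2\pi$-periodic in each variable, with $\|A-I\|_{C^r}<\varepsilon$ and the following properties.*

1. *$\lambda$ is an eigenvalue of infinite multiplicity of $H$ on the cylinder $\mathbb T\times\mathbb R\times\mathbb T_Q$, and also on $\mathbb R^2\times\mathbb T_Q$.*

2. *The equation $Hu=\lambda u$ has a smooth solution $u\not\equiv0$ on $\mathbb R^3$ such that, for some $C,c>0$,*
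$$u(x,y,t+2\pi)=e^{2\pi i/Q}u(x,y,t),\qquad |u(x,y,t)|\leq Ce^{-c(x^2+y^2)}. \tag{1.2}$$

3. *The Fermi variety at energy $\lambda$ contains the planes $k_3=1/Q$ and $k_3=-1/Q$.*

Replacing $A$ by $A(Q\,\cdot)$ gives eigenvalues on $\mathbb R\times\mathbb T^2$ and on $\mathbb R^2\times\mathbb T$. The same holds for a Laplace–Beltrami operator (Theorem 4.2). In higher dimensions we can add walls, or make the coefficients analytic.

**THEOREM 1.2.** *In each of the following cases there is a smooth periodic $A$ for which $H$ has an eigenvalue of infinite multiplicity on $\mathbb R^m\times U$.*

1. *$d\geq4$, $m\in\{1,2\}$, and $U$ is a suitable bounded smooth domain in $\mathbb R^{d-m}$, with either boundary condition.*
2. *$d\geq5$, $m=2$, and $U$ is a ball, with either boundary condition.*
3. *$d=4$, $m\in\{1,2\}$, and $U=\mathbb T^{4-m}$. Here $A$ is real-analytic.*

Krymskii, Logunov and Pagano [12] constructed rapidly decaying eigenfunctions on $\mathbb R\times\mathbb T^2$ for $C^1$ coefficients that are not periodic along the axis. Theorem 1.1 shows that super-exponential decay is compatible with smoothness and periodicity together.

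We do not obtain an eigenfunction in $L^2(\mathbb R^3)$. However, Thomas's argument works for each fixed real value of the transversal quasi-momentum, and Theorem 1.1 shows that no argument with this property can handle general $A$, even near the identity. Three-dimensional waveguides with walls, and the Euclidean Laplacian in curved periodic domains, are not covered by our examples.

Section 2 contains two identities for a class of operators, and the solutions of a model operator. In Section 3 we perturb the model so that it has a solution with Gaussian decay in $y$. Theorems 1.1 and 1.2 are proved in Sections 4 and 5. Section 6 gives a counterpart for parabolic equations that are periodic in time.

We close with the idea of the proof. Weder [21] solves an inverse problem for time-periodic potentials by combining two devices. The first is the Howland–Floquet method, in which a periodic variable becomes a coordinate whose Fourier modes are coupled channels. The second is a family of exponentially growing multi-channel solutions that is analytic in the complex momentum.

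The operator that we design has two similar features. The variable $t$ supplies the channels. With $z=x+iy$, we arrange that

$$e^{i\xi z}\,w(x,y,t),\qquad \xi\in\mathbb C, \tag{1.3}$$

are all solutions, with one amplitude $w$ that does not depend on $\xi$. As $y$ increases, $w$ passes back and forth between two channels, and at each passage it gains one unit of momentum in $x$. Its rate of decay therefore grows linearly.

Two ingredients come from earlier work. Flat bands generated by holomorphic multipliers are known for the Pauli operator [1], [3], and for the system that models twisted bilayer graphene [19]. Cutting off one mode where another one dominates goes back to the counterexamples to unique continuation of Pliś [15]; see also [13].

## 2 The Model Operator

Let $p,q$ and $h>0$ be smooth real functions of $(x,y,t)$. We define

$$X=\partial_x+p\,\partial_t,\qquad Y=\partial_y+q\,\partial_t,\qquad v=p+iq,$$

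$$L_{v,h}=X^*X+Y^*Y-\partial_t\,h\,\partial_t,\qquad Z_v=\partial_x+i\partial_y+v\,\partial_t+\tfrac12v_t, \tag{2.1}$$

where $X^*=-X-p_t$ and $Y^*=-Y-q_t$. Then $L_{v,h}=-\nabla\cdot A_{v,h}\nabla$ with the positive definite matrix

$$A_{v,h}=\begin{pmatrix}1&0&p\\0&1&q\\p&q&h+p^2+q^2\end{pmatrix}. \tag{2.2}$$

**LEMMA 2.1.** *Let $w$ be a smooth function with $Z_vw=0$.*

1. *If $F$ is a holomorphic function of $z$, then $Z_v(Fw)=0$ and $L_{v,h}(Fw)=F\,L_{v,h}w$.*

2. *With $B=Xq-Yp$,*
$$\operatorname{Im}\big(\bar w\,L_{v,h}w\big)=\partial_t\Big(\tfrac12B|w|^2-h\operatorname{Im}(\bar w\,w_t)\Big). \tag{2.3}$$

*Proof:* We have $XF=F'$, $YF=iF'$ and $F_t=0$. Hence $Z_v$ commutes with multiplication by $F$, and

$$X^*X(Fw)=F\,X^*Xw-F'(2Xw+p_tw)-F''w,$$

$$Y^*Y(Fw)=F\,Y^*Yw-iF'(2Yw+q_tw)+F''w.$$

Adding, we get $L_{v,h}(Fw)=F\,L_{v,h}w-2F'Z_vw$. This proves 1).

The operators $\mathcal X=X+\frac12p_t$ and $\mathcal Y=Y+\frac12q_t$ are real and formally skew-symmetric. Moreover, $X^*X+Y^*Y$ differs from $-\mathcal X^2-\mathcal Y^2$ by multiplication by a real function. Since $Z_v=\mathcal X+i\mathcal Y$,

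$$-\mathcal X^2-\mathcal Y^2=-(\mathcal X-i\mathcal Y)Z_v+i[\mathcal X,\mathcal Y]. \tag{2.4}$$

The commutator is real and skew-symmetric with principal part $B\partial_t$, so it equals $B\partial_t+\frac12B_t$. Therefore

$$\operatorname{Im}\big(\bar w\,(X^*X+Y^*Y)w\big)=B\operatorname{Re}(\bar w\,w_t)+\tfrac12B_t|w|^2=\tfrac12\partial_t\big(B|w|^2\big).$$

Finally, $\operatorname{Im}(\bar w\,\partial_t(hw_t))=\partial_t(h\operatorname{Im}(\bar w\,w_t))$. ∎

Fix a smooth, real, $2\pi$-periodic function $f(y)$ such that

$$f(y)=y+\tfrac12y^2\quad\text{for } |y|\leq1,\qquad f(y)=(\pi-y)+\tfrac12(\pi-y)^2\quad\text{for } |y-\pi|\leq1,$$

with $f>0$ on $(0,\pi)$ and $f<0$ on $(-\pi,0)$. Thus $f$ has the sign $(-1)^j$ on $I_j=(\pi j,\pi j+\pi)$, and

$$f''(y)=1\quad\text{if }\operatorname{dist}(y,\pi\mathbb Z)\leq1. \tag{2.5}$$

Fix an integer $Q\geq3$, and put

$$\beta=2/Q,\qquad v_0=-\beta f'(y),\qquad \zeta=t-i\beta f(y).$$

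Our model operator is $L_{v_0,1}=-(\partial_x+v_0\partial_t)^2-\partial_y^2-\partial_t^2$. For real $n$, direct differentiation of $e^{in\zeta}=e^{int+n\beta f}$ gives

$$Z_{v_0}e^{in\zeta}=0,\qquad L_{v_0,1}\,e^{in\zeta}=(n^2-n\beta f'')\,e^{in\zeta}. \tag{2.6}$$

Let $N$ be a large integer, and define

$$n_j=(-1)^jN+\beta/2,\qquad \Lambda=N^2-\beta^2/4.$$

The two values of $n_j$ label our two channels. They satisfy

$$n_j+n_{j\pm1}=\beta,\qquad n_j^2-n_j\beta=\Lambda. \tag{2.7}$$

By (2.5)–(2.7) and Lemma 2.1, for every $j$ and every holomorphic $F$,

$$L_{v_0,1}\big(Fe^{in_j\zeta}\big)=\Lambda\,Fe^{in_j\zeta}\quad\text{where }\operatorname{dist}(y,\pi\mathbb Z)\leq1. \tag{2.8}$$

So the two channels solve the same equation near the zeros of $f$, which is where they exchange dominance.

## 3 The Switching of Channels

Take a real function $\chi_0\in C_0^\infty\big((-\frac34,\pi+\frac34)\big)$ that equals $1$ on $[-\frac14,\pi+\frac14]$. Put

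$$\chi_j(y)=\chi_0(y-\pi j),\qquad g_j(z)=e^{ijz+\pi j^2/2},$$

and define the locally finite sum

$$w=\sum_{j\in\mathbb Z}\chi_j(y)\,g_j(z)\,e^{in_j\zeta}. \tag{3.1}$$

The function $w$ is not identically zero, and it is $2\pi$-periodic in $x$. Since $g_{j+2}(z+2\pi i)=e^{2iz-2\pi}g_j(z)$ and $n_j\in\mathbb Z+1/Q$,

$$w(x,y+2\pi,t)=e^{2iz-2\pi}\,w(x,y,t),\qquad w(x,y,t+2\pi)=e^{2\pi i/Q}\,w(x,y,t). \tag{3.2}$$

Also, $|g_j|=\exp\big(((y-\pi j)^2-y^2)/2\pi\big)$, so that

$$|w|\leq C_N\,e^{-y^2/2\pi}. \tag{3.3}$$

We keep $Q$ fixed and let $N\to\infty$. A smooth function that depends on $N$ will be called *negligible* if it and each of its derivatives are uniformly $O(N^{-l})$ for every $l$.

**LEMMA 3.1.** *For $N$ large there are smooth functions $v,h,\rho$ on $\mathbb R^3$, $2\pi$-periodic in each variable, with $h$ and $\rho$ real, such that*

$$Z_vw=0,\qquad L_{v,h}\,w=\rho\,w. \tag{3.4}$$

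*The functions $v-v_0$, $h-1$ and $\rho-\rho_0$ are negligible, where*

$$\rho_0=\Lambda+n_j\beta\,(1-f'')\quad\text{for }y\in\overline{I_j}. \tag{3.5}$$

*Proof:* By (2.5), $\rho_0$ is smooth and periodic. Denote

$$\Sigma=\big\{y:\tfrac14\leq\operatorname{dist}(y,\pi\mathbb Z)\leq\tfrac34\big\}.$$

For $y\notin\Sigma$ we take $(v,h,\rho)=(v_0,1,\rho_0)$. If $\operatorname{dist}(y,\pi\mathbb Z)>\frac34$, then $w=g_je^{in_j\zeta}$ with $y\in I_j$, and (3.4) follows from (2.6), (2.7) and Lemma 2.1. If $\operatorname{dist}(y,\pi\mathbb Z)<\frac14$, then $w$ is a sum of two terms of this form, and (3.4) follows from (2.6) and (2.8).

Now let $J$ be a connected component of $\{\frac18<\operatorname{dist}(y,\pi\mathbb Z)<1\}$, say $J\subset I_j$. Let $I_{j'}$, with $j'=j\pm1$, be the neighbouring interval that is nearer to $J$. Write $n=n_j$, $n'=n_{j'}$ and $\chi=\chi_{j'}$. For $y\in J$ we have $w=g_jW$, where

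$$W=e^{in\zeta}(1+\chi E),\qquad E=\frac{g_{j'}}{g_j}\,e^{i(n'-n)\zeta}. \tag{3.6}$$

Since $n'-n=\mp2N$, the function $E$ is $2\pi$-periodic in $x$ and $t$. It is unchanged when $y,j,j'$ are replaced by $y+2\pi,j+2,j'+2$. Furthermore,

$$|E|=|g_{j'}/g_j|\,e^{-2N\beta|f|},$$

and $|f|$ is bounded away from zero on $J$. Hence $E$ is negligible, and $W$ has no zeros for $N$ large. By Lemma 2.1 it is enough to obtain (3.4) with $W$ in place of $w$.

*Step 1: the choice of $v$.* We put $v=v_0+\sigma$, where

$$\sigma=-\chi'\;\frac{2E/\beta+\chi E^2/n'}{(1+\chi E)^2}. \tag{3.7}$$

This function is negligible and periodic in $x$ and $t$, and it vanishes for $y\notin\Sigma$. We have

$$2W\,Z_vW=2W\,Z_{v_0}W+\partial_t(\sigma W^2).$$

By (2.6), $Z_{v_0}W=i\chi'Ee^{in\zeta}$. So the first term on the right equals $2i\chi'e^{2in\zeta}(E+\chi E^2)$.

By (2.7), the functions $e^{2in\zeta}E$ and $e^{2in\zeta}E^2$ depend on $t$ through the factors $e^{i\beta t}$ and $e^{2in't}$, respectively. Therefore

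$$\partial_t(\sigma W^2)=-\chi'\,\partial_t\Big[e^{2in\zeta}\big(2E/\beta+\chi E^2/n'\big)\Big]=-2i\chi'e^{2in\zeta}(E+\chi E^2).$$

It follows that $Z_vW=0$.

*Step 2: the choice of $h$.* Define

$$R=W^{-1}L_{v,1}W-\Lambda.$$

This function is periodic in $x$ and $t$. By (2.8) it vanishes for $y\notin\Sigma$, where $\chi$ is locally constant and $\sigma=0$.

It is also negligible. Indeed, $e^{-in\zeta}(L_{v_0,1}-\Lambda)e^{in\zeta}$ annihilates constants on $J$, and its coefficients are $O(N^2)$ together with all their derivatives. The functions $\sigma$ and $\chi E$ are negligible.

Since $Z_vW=0$, formula (2.3) applies. It shows that $|W|^2\operatorname{Im}R$ is the $t$-derivative of a function that is $2\pi$-periodic in $t$. As $|e^{in\zeta}|$ does not depend on $t$, we obtain

$$\int_0^{2\pi}|1+\chi E|^2\operatorname{Im}R\;dt=0\quad\text{for all }x,y. \tag{3.8}$$

Moreover, $\operatorname{Im}(W_t/W)-n$ is negligible and $|n|\geq N-1$. Hence we may define the real function

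$$\eta=\frac{1}{|1+\chi E|^2\operatorname{Im}(W_t/W)}\int_0^t|1+\chi E|^2\operatorname{Im}R\;dt'. \tag{3.9}$$

It is negligible and periodic in $x$, and it vanishes for $y\notin\Sigma$. By (3.8) it is periodic in $t$. With $h=1+\eta$,

$$\operatorname{Im}\big(\overline W\,L_{v,h}W\big)=|W|^2\operatorname{Im}R-\partial_t\big(\eta\operatorname{Im}(\overline W\,W_t)\big)=0. \tag{3.10}$$

*Step 3: the choice of $\rho$.* We put

$$\rho=W^{-1}L_{v,h}W=\Lambda+R-W^{-1}\partial_t(\eta W_t).$$

This function is real by (3.10), and periodic in $x$ and $t$. On $J$ we have $\rho_0=\Lambda$, so $\rho-\rho_0$ is negligible and vanishes for $y\notin\Sigma$.

On $J\setminus\Sigma$ the three functions agree with $(v_0,1,\rho_0)$, so they are smooth on $\mathbb R^3$. The formulas on $J+2\pi$ are the translates of those on $J$, which gives the periodicity in $y$. ∎

The first relation in (3.2) changes the winding number of $w$ in $x$, so $w$ must have zeros. They lie on curves near the planes $y\in\pi\mathbb Z$, where the two channels have equal modulus. Because of (2.8) the operator needs no correction there, and we never divide by $w$ near its zeros.

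## 4 The Bound States

By Lemmas 2.1 and 3.1,

$$-\nabla\cdot A_{v,h}\nabla(Fw)=\rho\,Fw\quad\text{for every entire function }F(z). \tag{4.1}$$

By (3.5), $\rho/\Lambda\to1$ in $C^\infty$ as $N\to\infty$. In particular, $\rho>0$ for $N$ large. We remove this weight by a standard triangular change of variables.

**LEMMA 4.1.** *Let $A_0$ be a smooth, real, symmetric, positive definite matrix on $\mathbb R^d$, and let $\rho$ be a smooth positive function. Suppose that both are periodic with respect to a rectangular lattice $\Gamma$, and let $\lambda$ be the mean of $\rho$. Then there are a diffeomorphism $\kappa$ of $\mathbb R^d$ that commutes with the translations of $\Gamma$, and a periodic matrix $A$ of the same kind as $A_0$, such that*

$$-\nabla\cdot A_0\nabla u=\rho u\quad\Longrightarrow\quad-\nabla\cdot A\nabla(u\circ\kappa^{-1})=\lambda\,u\circ\kappa^{-1}.$$

*If $A_0$ and $\rho$ are real-analytic, so is $A$. If $A_0$ converges in $C^\infty$ and $\rho/\lambda\to1$ in $C^\infty$, then $A-A_0\to0$ in $C^\infty$.*

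*Proof:* Let $\mu_j(x_1,\dots,x_j)$ be the mean of $\rho/\lambda$ over the remaining variables, so that $\mu_0=1$ and $\mu_d=\rho/\lambda$. Define

$$\kappa_j(x)=\int_0^{x_j}\frac{\mu_j(x_1,\dots,x_{j-1},s)}{\mu_{j-1}(x_1,\dots,x_{j-1})}\,ds.$$

The integrand is positive and periodic, with mean $1$ in $s$. So $\kappa$ is a triangular diffeomorphism, $\kappa(x)-x$ is periodic, and $\det\kappa'=\rho/\lambda$. Changing variables in the weak form of the equation gives the result with

$$A\circ\kappa=(\det\kappa')^{-1}\,\kappa'A_0\,\kappa'^{\,T}.$$

The last two statements follow from these formulas. ∎

*Proof of Theorem 1.1:* Choose $Q$ so large that $\|A_{v_0,1}-I\|_{C^r}<\varepsilon/2$. Apply Lemma 4.1 to (4.1). As $N\to\infty$ the resulting matrix $A$ tends to $A_{v_0,1}$ in $C^\infty$. We fix $N$ so large that $\|A-I\|_{C^r}<\varepsilon$.

By (3.2) and (3.3), the functions

$$e^{ilz}\,w,\qquad l\in\mathbb Z,$$

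belong to $L^2(\mathbb T\times\mathbb R\times\mathbb T_Q)$. The functions

$$z^l\,e^{-z^2/4\pi}\,w,\qquad l=0,1,2,\dots,$$

are bounded by $C|z|^le^{-(x^2+y^2)/4\pi}$, and so they belong to $L^2(\mathbb R^2\times\mathbb T_Q)$. Each of the two families is linearly independent.

The map $\kappa$ commutes with $2\pi\mathbb Z^3$ and moves points by a bounded distance. Hence composition with $\kappa^{-1}$ preserves the periodicity conditions, square integrability and Gaussian decay. By elliptic regularity, an $L^2$ solution of $Hu=\lambda u$ lies in the domain of $H$. This proves 1). The function with $l=0$ in the second family gives 2).

For this $u$ and for $k'\in\mathbb C^2$, the series

$$u_{k'}=\sum_{\gamma\in2\pi\mathbb Z^2}e^{-ik'\cdot\gamma}\,u\big(\cdot+(\gamma,0)\big)$$

converges locally uniformly, by (1.2). It solves the equation and has quasi-momentum $(k',1/Q)$. At a point where $u\neq0$, it is an entire function of $k'$ with a non-zero Fourier coefficient. So $u_{k'}\not\equiv0$ for a dense set of $k'$. Since the Fermi variety is closed, it contains the plane $k_3=1/Q$. Using $\bar u$ gives the other plane. ∎

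The two planes are not equivalent modulo $\mathbb Z^3$. Hence this Fermi variety is reducible modulo the dual lattice, unless it is all of $\mathbb C^3$. See [11] for the irreducibility questions.

The theorem also has a geometric form.

**THEOREM 4.2.** *There is a smooth Riemannian metric on $\mathbb T^3$ whose Laplace–Beltrami operator has an eigenvalue of infinite multiplicity on each of the coverings $\mathbb T\times\mathbb R\times\mathbb T$ and $\mathbb R^2\times\mathbb T$.*

*Proof:* Let $g$ be the metric with $g^{-1}=A_{v,h}/h$. Since $\det A_{v,h}=h$, its volume density is $h$. So (4.1) reads $-\Delta_gu=(\rho/h)u$.

Consider the equation

$$-\Delta_g\psi=(\rho/h)\psi-\psi^5$$

on the torus. Small positive constants are subsolutions and large ones are supersolutions, so there is a smooth positive solution $\psi$. For $\tilde g=\psi^4g$ we get

$$\psi^6\,\Delta_{\tilde g}(u/\psi)=\psi\,\Delta_gu-u\,\Delta_g\psi=-\psi^5u.$$

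Thus $-\Delta_{\tilde g}(u/\psi)=u/\psi$. We use the two families of solutions from the previous proof, and dilate the coordinates by $Q$. ∎

## 5 The Waveguides in Higher Dimensions

In this section we prove Theorem 1.2.

*Proof of 1):* Take the operator of Theorem 1.1, dilated by $Q$. Add to it $-\Delta_s$ in the unit ball $\mathbb B\subset\mathbb R^{d-3}$, with the chosen boundary condition. Products of eigenfunctions are eigenfunctions of the sum. This gives examples with the cross-sections $\mathbb T\times\mathbb B$ for $m=2$, and $\mathbb T^2\times\mathbb B$ for $m=1$.

It remains to embed these cross-sections in Euclidean space. The map

$$(\theta,s)\mapsto\sqrt{2(a+s)}\,(\cos\theta,\sin\theta)$$

is an area-preserving embedding of $\mathbb T\times(-a,\infty)$ in the plane. Applied to $(t,s_1)$ with $a=2$, it embeds $\mathbb T\times\overline{\mathbb B}$ in $\mathbb R^{d-2}$. Applied once more with $a=3$, to $x$ and the first of the new coordinates, it embeds $\mathbb T^2\times\overline{\mathbb B}$ in $\mathbb R^{d-1}$.

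A volume-preserving change of variables keeps the form (1.1) and the boundary condition. We take $U$ to be the image. ∎

*Proof of 2):* With this much room, the Landau level example of [8] can be untwisted. Let $s\in U\subset\mathbb R^{d-2}$, and let $\theta$ be the polar angle in the $(s_1,s_2)$-plane. Denote by $\mathcal R(\alpha)$ the rotation of that plane through the angle $\alpha$. Consider

$$L=-(\partial_x+y\,\partial_\theta)^2-\partial_y^2-\Delta_s.$$

Take $\psi\neq0$ with $-\Delta_s\psi=\mu\psi$ and $\partial_\theta\psi=i\psi$, satisfying the boundary condition. Then the functions $z^le^{-z^2/4}e^{-y^2/2}\psi(s)$, $l\geq0$, are eigenfunctions of $L$ with eigenvalue $1+\mu$.

The operator $L$ commutes with the translations in $x$, and with the map

$$(x,y,s)\mapsto\big(x,\,y+2,\,\mathcal R(2x)s\big). \tag{5.1}$$

Since $d-2\geq3$, the loop $\mathcal R(2x)$, $0\leq x\leq2\pi$, is contractible in $SO(d-2)$. Let $G(x,y)$, $0\leq y\leq2$, be a smooth homotopy from the constant loop $I$ to this loop, stationary near $y=0$ and $y=2$. Extend it smoothly to all $y$ by the rule

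$$G(x,y+2)=\mathcal R(2x)\,G(x,y).$$

The substitution $s=G(x,y)s'$ preserves $\mathbb R^2\times U$ and the volume. It turns (5.1) into the translation $y\mapsto y+2$. So in the new variables $L$ has the form (1.1), with periodic coefficients. ∎

*Proof of 3):* We use two channel variables $t_1,t_2$, which makes cutoffs unnecessary. Put $e_1=e^{it_1}$, $e_2=e^{it_2}$ and $T=\partial_{t_1}+\partial_{t_2}$.

To a complex vector field $\mathbf v$ in the $t$ variables we associate the operator $\mathcal V=\mathbf v+\frac12\operatorname{div}_t\mathbf v$. The following four fields commute with $T$. Their operators act on $e_1,e_2$ as shown.

| $\mathbf v$ | $\mathcal Ve_1$ | $\mathcal Ve_2$ |
|---|---|---|
| $\partial_{t_1}$ | $ie_1$ | $0$ |
| $\partial_{t_2}$ | $0$ | $ie_2$ |
| $e^{i(t_2-t_1)}(3\partial_{t_1}+\partial_{t_2})$ | $2ie_2$ | $0$ |
| $e^{i(t_1-t_2)}(\partial_{t_1}+3\partial_{t_2})$ | $0$ | $2ie_1$ |

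Hence their linear combinations realize every $2\times2$ matrix on the span of $e_1$ and $e_2$.

For $\nu=1,2$ define

$$w_\nu(x,y)=e^{-y^2/2}\sum_{j\equiv\nu\ (\mathrm{mod}\ 2)}e^{ijx-(y-j)^2}.$$

The column vector $\mathbf w=(w_1,w_2)^T$ is real-analytic and $2\pi$-periodic in $x$. It satisfies

$$\mathbf w(x,y+2)=e^{2iz-2}\,\mathbf w(x,y),\qquad |\mathbf w|\leq Ce^{-y^2/2}. \tag{5.2}$$

It has no zeros. Indeed, the summand with $j$ nearest to $y$ has modulus at least $e^{-1/4}$. The other summands of the same parity contribute at most $2\sum_{l\geq1}e^{-(2l-1/2)^2}<\frac14$.

Therefore the matrix

$$M=-|\mathbf w|^{-2}\,\big((\partial_x+i\partial_y)\mathbf w\big)\,\mathbf w^*$$

is real-analytic. It is doubly periodic, because the multiplier in (5.2) is holomorphic. Let $\mathcal V$ be the combination of the four operators that realizes $M(x,y)$. Write

$$\partial_x+i\partial_y+\mathcal V=\mathcal X+i\mathcal Y$$

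with real operators $\mathcal X$ and $\mathcal Y$. These are skew-symmetric and commute with $T$. The same is true of $\mathcal B=[\mathcal X,\mathcal Y]$, which differentiates only in $t_1$ and $t_2$.

Let $u=F(z)(w_1e_1+w_2e_2)$ with $F$ entire. Then

$$(\mathcal X+i\mathcal Y)u=0,\qquad Tu=iu,\qquad -\Delta_tu=u.$$

As in (2.4), it follows that $-(\mathcal X^2+\mathcal Y^2)u=i\mathcal Bu=\mathcal BTu$. So for every constant $K$,

$$\big(-\mathcal X^2-\mathcal Y^2-\mathcal BT-K\Delta_t\big)u=Ku. \tag{5.3}$$

The operator on the left is real and symmetric. It therefore equals $-\nabla\cdot A_0\nabla+V$ with analytic periodic $A_0$ and $V$, where $V$ does not depend on $K$. For $K$ large, $A_0$ is positive definite and $\rho=K-V$ is positive.

We now apply Lemma 4.1. By (5.2), the choices $F=e^{ilz}$ give eigenfunctions for $m=1$, and the choices $F=z^le^{-z^2/4}$ give eigenfunctions for $m=2$. ∎

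## 6 The Time-Periodic Problem

For a parabolic equation that is periodic in time, the counterpart of our eigenfunctions is a solution that decays faster than every Floquet solution. Scalar equations in one space dimension have a complete Floquet theory [2], while for abstract equations it can fail [4]. The switching of channels gives a smooth scalar example.

**THEOREM 6.1.** *There is a smooth, real, symmetric, positive definite matrix $A(\tau,\cdot)$ on $\mathbb T^3$, periodic in $\tau$, such that $u_\tau=\nabla\cdot A\nabla u$ has a solution $u\not\equiv0$ with $\|u(\tau)\|_{L^2}\leq Ce^{-c\tau^3}$ for $\tau\geq0$.*

*Proof:* We use the coordinates $(x,t_1,t_2)$, with $e_1,e_2$ as in Section 5. The operator

$$\mathcal C=\nabla_t\cdot\cos(t_2-t_1)\begin{pmatrix}1&2\\2&1\end{pmatrix}\nabla_t$$

satisfies $\mathcal Ce_1=-e_2$ and $\mathcal Ce_2=-e_1$.

Let $\mathbf n(\tau)$, $0\leq\tau\leq1$, be a smooth real unit vector that equals $(1,0)^T$ near $0$ and $(0,1)^T$ near $1$. Put

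$$S=KI-\dot{\mathbf n}\mathbf n^T-\mathbf n\dot{\mathbf n}^T,\qquad P(\tau)=\partial_x^2+S_{11}\partial_{t_1}^2+S_{22}\partial_{t_2}^2+S_{12}\,\mathcal C.$$

For $K$ large, $P(\tau)$ is elliptic and in divergence form. On the span of $e^{ijx}e_1$ and $e^{ijx}e_2$ it acts as $-j^2-S$. So $u_\tau=Pu$ has a solution with coefficient vector $e^{-(j^2+K)\tau}\mathbf n(\tau)$. Thus the evolution over $[0,1]$ takes $e^{i(jx+t_1)}$ to $e^{-j^2-K}e^{i(jx+t_2)}$.

For $2\leq\tau\leq3$ we use $P(\tau-2)$, written in the coordinates $(x,t_2,t_1+x)$ of the torus. This takes $e^{i(jx+t_2)}$ to $e^{-j^2-K}e^{i((j+1)x+t_1)}$.

Near the ends of these two intervals the operators have constant coefficients. On $[1,2]$ and $[3,4]$ we join them smoothly by convex combinations, which multiply each exponential by a number in $(0,1]$. We then extend with period $4$.

The solution with $u(0)=e^{it_1}$ satisfies $u(4j)=c_je^{i(jx+t_1)}$, where $0<c_{j+1}\leq e^{-j^2}c_j$. Since $\|u(\tau)\|_{L^2}$ is non-increasing, the estimate follows. ∎
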